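\documentclass[oneside,reqno,11pt]{amsart}

\usepackage{geometry}
\usepackage{mathtools}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bK}{\mathbf{K}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
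\DeclareMathOperator{\rk}{rk}
\newcommand{\id}{\mathrm{id}}

\title[The Gromov--Yomdin property and parity of kernels]{The Gromov--Yomdin property and the parity of Fourier--Mukai kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the smooth complex projective varieties which satisfy the Gromov--Yomdin type conjecture of Kikuta--Takahashi.
The categorical entropy of every autoequivalence is the logarithm of its numerical spectral radius if and only if the Fourier--Mukai kernel of every autoequivalence has its cohomology sheaves only in even degrees or only in odd degrees.
The same criterion holds for any group of autoequivalences containing the tensor product with an ample line bundle.
It follows that a variety with big canonical or anticanonical bundle satisfies the conjecture exactly when all its autoequivalences are standard.
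It also follows that the conjecture fails on every variety of dimension at least two with a spherical object, such as the quintic threefold, and on every variety with numerically trivial canonical bundle which is not an \'etale quotient of an abelian variety.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

The topological entropy of a self-map is defined by counting orbits.
For holomorphic maps, it can be read off from a matrix.

\begin{thm}[\cite{Gro},\cite{Yom}]
A surjective endomorphism $f$ of a smooth complex projective variety $X$ satisfies $h_\mathrm{top}(f)=\log\rho(f^*)$, where $\rho(f^*)$ is the spectral radius of $f^*$ on $H^*(X,\C)$.
\end{thm}

Dimitrov--Haiden--Katzarkov--Kontsevich \cite{DHKK} attached a {\em categorical entropy} $h_0(\Phi)$ to an autoequivalence $\Phi$ of the derived category $D^b(X)$.
Write $[\Phi]$ for the action of $\Phi$ on the numerical Grothendieck group.
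Kikuta--Takahashi proposed the following analogue of the above theorem.

\begin{conj}[\cite{KT}, Conjecture 5.3]\label{conj}
Every autoequivalence $\Phi$ of $D^b(X)$ satisfies
\begin{equation}\label{eq:GY}
h_0(\Phi)=\log\rho([\Phi]).
\end{equation}
\end{conj}

Whether this is true depends on $X$.
It holds for curves \cite{Kik}, for varieties with ample canonical or anticanonical bundle \cite{KT}, for abelian surfaces \cite{Yos} and for bielliptic surfaces \cite{Yo1}.
Recently Yoshida \cite{Yo3} and Fan \cite{Fan3} proved it for all abelian varieties.
It fails for Calabi--Yau hypersurfaces of even dimension at least four \cite{Fan1}, K3 surfaces \cite{Ouc}, surfaces with a $(-2)$-curve \cite{Mat}, certain Calabi--Yau divisors in products of projective spaces \cite{BK1}, Enriques surfaces \cite{Yo1}, and hyperk\"ahler and Enriques manifolds \cite{Yo2}.

The counterexamples are compositions of functors which satisfy \eqref{eq:GY} individually.
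Indeed, spherical twists and $\PP$-twists satisfy it \cite{Ouc},\cite{Fan2}, and Kim \cite{Kim} explained this by comparing the twist along a spherical functor with its cotwist.
The problem of finding the dividing line between the two behaviors is raised in \cite{Fan2},\cite{Kim},\cite{BK2}.
Yoshida \cite{Yo2} singles out two main questions: which varieties satisfy Conjecture \ref{conj}, and which varieties have an autoequivalence of positive entropy?

We give a necessary and sufficient condition for each of these, in every dimension.
The proofs require no description of the group $\Aut D^b(X)$, which is unknown for most $X$.

\subsection{Results}

Let $X$ be a smooth complex projective variety of dimension $n$.
For $\Phi\in\Aut D^b(X)$, let $K_\Phi\in D^b(X\times X)$ be its Fourier--Mukai kernel and put $Z_\Phi=\Supp K_\Phi$.

\begin{dfn}
A subgroup $\Gamma\subset\Aut D^b(X)$ is {\em polarized} if it contains $-\otimes L$ for some ample line bundle $L$.
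It has the {\em Gromov--Yomdin property} if all its elements satisfy \eqref{eq:GY}.
It has {\em pure parity} if, for each $\Phi\in\Gamma$, the integers $i$ with $\cH^i(K_\Phi)\neq0$ are all even or all odd.
\end{dfn}

\begin{thm}\label{thm:main}
A polarized subgroup of $\Aut D^b(X)$ has the Gromov--Yomdin property if and only if it has pure parity.
In particular, Conjecture \ref{conj} holds for $X$ if and only if $\Aut D^b(X)$ has pure parity.
\end{thm}

The theorem combines an upper and a lower bound.
To state them, put
\begin{equation*}
b=b(\Gamma)=\max\{\dim\Supp\Phi(\cO_x)\mid\Phi\in\Gamma,\ x\in X\}.
\end{equation*}
Then $\dim Z_\Phi\leq n+b$ for all $\Phi\in\Gamma$, and we call $\Gamma$ {\em equidimensional} if equality holds for some $\Phi$.
We will see that an equidimensional polarized group determines a fibration $\pi:X\to B$, with fibers of pure dimension $b$ on which $\omega_X$ is numerically trivial, and that each $\Phi\in\Gamma$ covers an automorphism $f_\Phi$ of $B$.
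Let $\lambda(\Phi)$ be the spectral radius of $[\Phi]$ on the ideal generated by the class of a fiber.
Let $\mu(\Phi)$ be the spectral radius of $f_\Phi$ on the algebra generated by the divisor classes coming from $B$.

\begin{thm}[Upper bound]\label{thm:upper}
Let $\Gamma$ be a polarized group of pure parity.
Then $\Gamma$ is equidimensional, and every $\Phi\in\Gamma$ satisfies
\begin{equation*}
h_0(\Phi)\leq\log\lambda(\Phi)+\log\mu(\Phi)\leq\log\rho([\Phi]).
\end{equation*}
\end{thm}

\begin{thm}[Lower bound]\label{thm:lower}
Let $\Gamma$ be a group containing the functor $L=-\otimes L$ for a sufficiently ample line bundle $L$.
\begin{itemize}
\item[(1)] Assume that $b\geq1$.
Then there are $\Psi\in\Gamma$ and a constant $C$ such that
\begin{equation*}
h_0(\Psi L^{-k})\geq b\log k-C\quad\text{for } k\gg0.
\end{equation*}
If $\Gamma$ is not equidimensional, then moreover $\rho([\Psi L^{-k}])=o(k^b)$.
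\item[(2)] Assume that $\Gamma$ is equidimensional and does not have pure parity.
Then there are $\Psi\in\Gamma$ and $c>0$ such that
\begin{equation*}
h_0(\Psi L^{-k})\geq\log\rho([\Psi L^{-k}])+c\quad\text{for } k\gg0.
\end{equation*}
\end{itemize}
\end{thm}

The kernels of autoequivalences of an abelian variety are shifted sheaves \cite[Proposition 3.2]{Orl1}, so Theorem \ref{thm:main} recovers \eqref{eq:GY} in that case.
It also decides the conjecture in the following cases.
Recall that an autoequivalence is {\em standard} if it is a composition of an automorphism, a tensor product with a line bundle and a shift.

\begin{cor}\label{cor:big}
Assume that $\omega_X$ or $\omega_X^{-1}$ is big, for instance that $X$ is of general type, weak Fano or toric.
Then Conjecture \ref{conj} holds for $X$ if and only if every autoequivalence of $D^b(X)$ is standard.
\end{cor}

\begin{cor}\label{cor:sph}
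If $n\geq2$ and $D^b(X)$ contains a spherical object or a $\PP$-object, then Conjecture \ref{conj} fails for $X$.
In particular, it fails for every strict Calabi--Yau manifold of dimension at least two.
\end{cor}

\begin{cor}\label{cor:CY}
If $\omega_X$ is numerically trivial and Conjecture \ref{conj} holds for $X$, then $X$ is an \'etale quotient of an abelian variety.
\end{cor}

Theorem \ref{thm:lower} (1) also reduces the second question to the corresponding one for automorphisms.

\begin{cor}\label{cor:pos}
The category $D^b(X)$ has an autoequivalence of positive categorical entropy if and only if it has a non-standard autoequivalence or $X$ has an automorphism of positive topological entropy.
\end{cor}

\begin{rmk}
Theorem \ref{thm:main} is a statement about groups.
A single autoequivalence can satisfy \eqref{eq:GY} although its kernel has cohomology of both parities; the inverse of the twist along $\cO_X$ on a K3 surface is an example.
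We do not know whether a polarized group of pure parity can contain an element whose kernel is not a shifted sheaf.
\end{rmk}

Several ideas below have earlier sources.
Composing a twist with a negative line bundle to obtain a counterexample goes back to Fan \cite{Fan1}, and is used in \cite{Ouc},\cite{Mat},\cite{Yo2}.
The counterexamples of Barbacovi--Kim \cite{BK1} exploit the difference between the total dimension of a graded space of morphisms and its Euler characteristic.
The geometry of $Z_\Phi$ was studied by Kawamata \cite{Kaw} and Uehara \cite{Ueh}.
Our estimate in the direction of the base follows Gromov's volume estimate \cite{Gro}, and the splitting into $\lambda$ and $\mu$ is analogous to the product formula for dynamical degrees \cite{DN}.

\subsection{Structure of the paper}

Section \ref{sec2} collects facts on entropy and kernels and constructs the fibration $\pi$.

Section \ref{sec3} contains the proofs of Theorems \ref{thm:upper} and \ref{thm:lower}.
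For the lower bound, we approximate $L^{-k}$ by a sum of $\binom kb$ restrictions to linear sections of codimension $b$.
A local inequality then shows that cohomology of both parities makes lengths grow strictly faster than Euler characteristics, even if it occurs over a single point of $B$.
For the upper bound, pure parity forces the kernels to be Cohen--Macaulay at the generic points of products of fibers.
This bounds the growth along every fiber by an Euler characteristic.

Theorem \ref{thm:main} and Corollaries \ref{cor:big} and \ref{cor:pos} are deduced in Section \ref{sec4}.

Section \ref{sec5} applies the criterion to the three kinds of twists considered in \cite{Kim}, and proves Corollaries \ref{cor:sph} and \ref{cor:CY}.

\subsection{Conventions}

We work over $\C$.
Points are closed unless we speak of generic or scheme points, and functors between derived categories, including $\otimes$ and restrictions, are derived.
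The first factor of $X\times X$ is the source of a Fourier--Mukai functor.
The letter $C$ denotes positive constants which may change from line to line.

In Sections \ref{sec2} and \ref{sec3}, $\Gamma$ is a polarized group.
Replacing $L$ by a power, we assume that $L$ is very ample and that $L\otimes\omega_X^{-1}$ is ample; this is the meaning of ``sufficiently ample'' above.
We put $H=c_1(L)$ and $G=\bigoplus_{i=1}^{n+1}L^i$.
Through the Chern character, we identify the real numerical Grothendieck group $\cN(X)$ with the ring of real cycles modulo numerical equivalence, and we fix a norm on it.

\section{Preliminaries}\label{sec2}

\subsection{Categorical entropy}

For a set $\cS$ of objects and an object $E$, let $\delta(\cS,E)$ be the least $N$ such that $E$ is a direct summand of an iterated extension of $N$ shifts of objects of $\cS$.
This number does not increase under exact functors, and
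\begin{equation*}
\delta(\cS,E)\leq\delta(\cS',E)\sup_{E'\in\cS'}\delta(\cS,E').
\end{equation*}
The object $G$ is a split-generator of $D^b(X)$ \cite[Theorem 4]{Orl2}.
Hence $G\boxtimes G$ split-generates $D^b(X\times X)$, and $G\boxtimes\cO_U$ split-generates $D^b(X\times U)$ for a smooth affine variety $U$ \cite[Lemma 3.4.1]{BV}.

\begin{dfn}[\cite{DHKK}]
The {\em categorical entropy} of $\Phi$ is $h_0(\Phi)=\lim_{m\to\infty}\frac1m\log\delta(G,\Phi^mG)$.
\end{dfn}

The next result is the source of most of our uniform constants.

\begin{lem}[\cite{Tho}, Lemma 3.14]\label{lem:Tho}
Let $Y$ be a smooth quasi-projective variety and $G_Y$ be a split-generator of $D^b(Y)$.
If $E,E'\in D^b(Y)$ and $\Supp E'\subset\Supp E$, then $E'$ lies in the thick tensor ideal generated by $E$.
Equivalently, $\delta(E\otimes G_Y,E')<\infty$.
\end{lem}

We often apply it to kernels.
If $\delta(K,K')\leq C$ on $X\times X$, then the associated functors satisfy $\delta(\Phi_KE,\Phi_{K'}E)\leq C$ for every $E$.

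Following \cite{CL}, a {\em rank function} is a nonnegative real function $r$ on isomorphism classes of objects which is invariant under shifts, additive on direct sums and subadditive on exact triangles.
It satisfies $r(E)\leq\delta(\cS,E)\sup_\cS r$.
Examples are $\hom(E,E')=\dim\Hom^*(E,E')$ as a function of either variable, and
\begin{equation*}
|E|=\dim H^*(X,G\otimes E).
\end{equation*}

\begin{lem}[cf.\ \cite{DHKK}]\label{lem:size}
For every rank function $r$ on $D^b(X)$, there is a constant $C$ with $r(E)\leq C|E|$ for all $E$.
Moreover, for every autoequivalence $\Phi$ and every object $E$,
\begin{equation*}
\limsup_{m\to\infty}\frac1m\log r(\Phi^mE)\leq\lim_{m\to\infty}\frac1m\log|\Phi^mG|=h_0(\Phi).
\end{equation*}
\end{lem}

\begin{proof}
The functor with kernel $G\boxtimes G$ sends $E$ to $H^*(X,G\otimes E)\otimes G$.
Since $\delta(G\boxtimes G,\cO_\Delta)<\infty$, we get $\delta(G,E)\leq C|E|$.
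The assertions follow from this and from the inequality $r'(E)\leq\delta(G,E)r'(G)$ for the rank functions $r'=r$, $|\cdot|$ and $r\circ\Phi^m$.
\end{proof}

\begin{thm}[\cite{KST}, Theorem 2.13]\label{thm:KST}
Every autoequivalence $\Phi$ of $D^b(X)$ satisfies $h_0(\Phi)\geq\log\rho([\Phi])$.
\end{thm}

\subsection{Fourier--Mukai kernels}

We use the following standard facts \cite[Chapters 3--6]{Huy}.
Supports commute with pullbacks, and the support of a tensor product is the intersection of the supports.
The set $Z_\Phi(x)=\{y\mid(x,y)\in Z_\Phi\}$ is the support of $\Phi(\cO_x)$, and it is nonempty and connected.
In particular $Z_\Phi$ is connected.
Up to a line bundle and a shift, $K_{\Phi^{-1}}$ is the transpose of $K_\Phi^\vee$, so $Z_{\Phi^{-1}}$ is the transpose of $Z_\Phi$.
If every $Z_\Phi(x)$ is finite, then $\Phi$ is standard \cite[Lemma 4.5, Corollaries 5.23 and 6.14]{Huy}.
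Thus $b=0$ if and only if all elements of $\Gamma$ are standard.

We write $\Phi^t$ for the functor whose kernel is the transpose of $K_\Phi$.
Then
\begin{equation}\label{eq:transpose}
H^*(X,E'\otimes\Phi E)\cong H^*(X,\Phi^tE'\otimes E).
\end{equation}

For a complex $E$, let $\cH^+(E)$ and $\cH^-(E)$ be the sums of its cohomology sheaves of even and odd degree, and put $\cH(E)=\cH^+(E)\oplus\cH^-(E)$.
We call $E$ {\em even} if $\cH^-(E)=0$ and {\em odd} if $\cH^+(E)=0$.
We say that $E$ is {\em mixed} at a point which lies in both $\Supp\cH^+(E)$ and $\Supp\cH^-(E)$.
Since $Z_\Phi$ is connected, $K_\Phi$ is even or odd if and only if it is nowhere mixed.

The following is a variant of the rigidity of Koszul homology (cf.\ \cite{Aus}).

\begin{lem}\label{lem:Koszul}
Let $f$ be an element of the maximal ideal of a Noetherian local ring, $P$ be a bounded complex with finitely generated cohomology, and $P'=\Cone(f:P\to P)$.
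If $P'$ is even (resp.\ odd), then so is $P$.
In that case, $f$ is a nonzerodivisor on $\cH(P)$ and $\cH(P')\cong\cH(P)/f\cH(P)$.
\end{lem}

\begin{proof}
Use Nakayama's lemma and the exact sequences
\begin{equation*}
0\to\cH^i(P)/f\cH^i(P)\to\cH^i(P')\to\mathrm{Ker}(f|_{\cH^{i+1}(P)})\to0.\qedhere
\end{equation*}
\end{proof}

\begin{lem}\label{lem:chain}
For autoequivalences $\Phi_1,\dots,\Phi_j$, put $\bK=\bigotimes_{i=1}^jp_{i-1,i}^*K_{\Phi_i}\in D^b(X^{j+1})$, where the factors of $X^{j+1}$ are numbered from $0$ to $j$.
\begin{itemize}
\item[(1)] If $(x_0,\dots,x_j)\in\Supp\bK$ and some $K_{\Phi_i}$ is mixed at $(x_{i-1},x_i)$, then $\bK$ is mixed at $(x_0,\dots,x_j)$.
\item[(2)] If $\bK$ is nowhere mixed and $\xi$ is a scheme point of $\Supp\bK$, then the projective dimension of $\cH(\bK)$ at $\xi$ is the sum of the projective dimensions of the $\cH(K_{\Phi_i})$ at $p_{i-1,i}(\xi)$.
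\item[(3)] For $a\gg0$, the autoequivalence $\Psi=\Phi_jL^a\cdots L^a\Phi_2L^a\Phi_1$ satisfies
\begin{equation*}
\Supp\cH^\pm(K_\Psi)=p_{0,j}(\Supp\cH^\pm(\bK)).
\end{equation*}
In particular, $Z_\Psi$ is the composition of the relations $Z_{\Phi_i}$.
\end{itemize}
\end{lem}

\begin{proof}
The complex $\bK$ is the restriction of $K_{\Phi_1}\boxtimes\dots\boxtimes K_{\Phi_j}$ along an embedding $X^{j+1}\subset X^{2j}$, which is locally cut out by a regular sequence.
The total cohomology of this external product is the external product of the $\cH(K_{\Phi_i})$.
So (1) follows by applying Lemma \ref{lem:Koszul} repeatedly.

In (2), the same lemma shows that the sequence is regular on the total cohomology, and that $\cH(\bK)_\xi$ is the derived tensor product of the pullbacks of the $\cH(K_{\Phi_i})$.
Hence the tensor product of the pullbacks of their minimal free resolutions is a minimal free resolution of $\cH(\bK)_\xi$.

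For (3), we have $K_\Psi=p_{0,j*}(\bK\otimes M^a)$ with $M=\bigotimes_{0<i<j}p_i^*L$, which is relatively ample.
For $a\gg0$, the sheaves $\cH^i(\bK)\otimes M^a$ have no higher direct images and are relatively globally generated.
\end{proof}

Taking $\Psi=\Phi L^a\Phi^{-1}$ with $\dim Z_\Phi(x)=b$ in Lemma \ref{lem:chain} (3), we obtain the following.

\begin{cor}\label{cor:square}
There are $\Psi\in\Gamma$ and an irreducible closed subset $W\subset X$ of dimension $b$ such that $W\times W\subset Z_\Psi$.
\end{cor}

Let $\Sigma$ be the product of $b$ copies of the linear system of $L$.
For $\Lambda=(D_1,\dots,D_b)\in\Sigma$, put $\cO_\Lambda=\cO_{D_1}\otimes\dots\otimes\cO_{D_b}$, and denote its support also by $\Lambda$.
The integer
\begin{equation*}
\varepsilon(\Phi)=\chi(X,\Phi(\cO_x)\otimes\cO_\Lambda)
\end{equation*}
depends only on the image of the class of a point under $[\Phi]$.

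\subsection{The fibration}\label{sec:fib}

In this subsection, $\Gamma$ is equidimensional.

\begin{prop}\label{prop:fib}
There is a surjective morphism $\pi:X\to B$ onto a normal projective variety, with connected fibers of pure dimension $b$, which has the following properties.
\begin{itemize}
\item[(1)] There is a homomorphism $\Gamma\to\Aut(B)$, $\Phi\mapsto f_\Phi$, such that $\pi(y)=f_\Phi(\pi(x))$ for all $(x,y)\in Z_\Phi$.
\item[(2)] There is $\Omega\in\Gamma$ with $Z_\Omega=X\times_BX$ as sets.
\item[(3)] For $\Phi\in\Gamma$ and a line bundle $M$ on $B$, there is a line bundle $M'$ on $X$, numerically equivalent to $\pi^*f_{\Phi*}M$, such that $\Phi(-\otimes\pi^*M)\cong\Phi(-)\otimes M'$.
\item[(4)] The bundle $\omega_X$ has degree zero on every curve in a fiber.
\end{itemize}
\end{prop}

\begin{proof}
Take $\Phi\in\Gamma$ and an irreducible component $Z\subset Z_\Phi$ of dimension $n+b$.
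The fibers of both projections $Z\to X$ have dimension at most $b$.
So both projections are surjective, with fibers of pure dimension $b$.
As $X$ is normal, there is a morphism $\gamma$ from $X$ to the Chow variety of $X$ such that the cycle $\gamma(x)$ has support $Z(x)$ \cite[I.3.17 and I.3.21]{Kol}.
Let $\pi$ be the Stein factorization of $\gamma$.

Put $\Omega=\Phi^{-1}L^a\Phi$ and $\Omega'=\Phi L^a\Phi^{-1}$ with $a\gg0$.
If $\pi(x)=\pi(x')$, then $Z(x)=Z(x')$, and so $(x,x')\in Z_\Omega$ by Lemma \ref{lem:chain} (3).
Thus $X\times_BX\subset Z_\Omega$, and the fibers of $\pi$ have dimension at most $b$.
Conversely, given $x$, choose $y\in Z(x)$ and a component $W\ni x$ of $\{x'\mid(x',y)\in Z\}$.
For $x'\in W$, the cycle $\gamma(x')$ is supported in $Z_{\Omega'}(y)$, which has dimension at most $b$.
So $\gamma(W)$ is countable, hence a point.
Since $\dim W=b$, the fibers of $\pi$ have pure dimension $b$.

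Let $\Psi\in\Gamma$, let $F$ be a fiber and let $x\in F$.
The set $Z_\Psi(F)$ is closed and connected.
The union of the fibers meeting it lies in $Z_{\Omega L^a\Psi L^a\Omega}(x)$ for $a\gg0$, so it has dimension at most $b$.
Therefore $Z_\Psi(F)$ lies in a single fiber.
Applying this also to $\Psi^{-1}$, we see that the closed set $(\pi\times\pi)(Z_\Psi)$ is the graph of a bijection $f_\Psi$.
It is an automorphism by Zariski's main theorem.
This proves (1), and (2) follows since $Z_\Omega$ contains the diagonal.

For (3), the object $\Phi^{-1}(\cO_y)$ is supported on a fiber, near which $\pi^*M$ is trivial.
Hence $\Phi(\Phi^{-1}(-)\otimes\pi^*M)$ fixes every $\cO_y$, so it is the tensor product with a line bundle $M'$ \cite[Corollary 5.23]{Huy}.
Thus $K_\Phi\otimes p_1^*\pi^*M\cong K_\Phi\otimes p_2^*M'$.
Pull this back to the normalization of a curve in $Z_\Phi$ and take a cohomology sheaf of positive rank.
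It follows that $p_1^*\pi^*M$ and $p_2^*M'$ have the same degree on the curve.
Every curve in $X$ is the image under $p_2$ of such a curve, so (3) follows from (1).
The same degree argument, applied to $\Omega(\cO_x)\otimes\omega_X\cong\Omega(\cO_x)$, gives (4).
\end{proof}

Fix an embedding $B\subset\PP^e$, and regard $\pi$ also as a morphism to $\PP^e$.
Put
\begin{equation*}
A=\pi^*\cO(1),\qquad\kappa=(\pi\times\pi)^*\cO_{\Delta_{\PP^e}},\qquad\kappa_t=\pi^*\cO_t\quad(t\in\PP^e).
\end{equation*}
The complex $\kappa$ is the kernel of $\pi^*\pi_*$.
It has support $X\times_BX$, and its restriction to $\{y\}\times X$ is $\kappa_{\pi(y)}$.
Also $\kappa_t^\vee\cong\kappa_t[-e]$.

\begin{lem}\label{lem:thin}
Let $E=\Phi(\cO_x)$ with $\Phi\in\Gamma$, and put $t=f_\Phi(\pi(x))$.
Then $E\otimes\kappa_t$ is a direct sum of $2^e$ shifts of $E$.
\end{lem}

\begin{proof}
The object $E$ is supported on $\pi^{-1}(t)$.
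Near this fiber, $\kappa_t$ is the Koszul complex of $e$ functions vanishing on it.
They act nilpotently on $E$.
Since $\End(E)=\C$, they act by zero on $E$, hence on any direct sum of shifts of $E$.
\end{proof}

Let $d=n-b$ and $\alpha=c_1(A)$.
Let $\cA\subset\cN(X)$ be the subalgebra generated by the first Chern classes of line bundles pulled back from $B$.
By Proposition \ref{prop:fib} (3), $f_{\Phi*}$ induces a graded automorphism $\varphi$ of $\cA$ such that
\begin{equation}\label{eq:semilinear}
[\Phi](\beta v)=\varphi(\beta)\,[\Phi]v\qquad(\beta\in\cA,\ v\in\cN(X)).
\end{equation}
The part of $\cA$ of degree $d$ is spanned by $\alpha^d$, which is a positive multiple of the class of a general fiber and is fixed by $\varphi$.
So $V=\alpha^d\cN(X)$ is invariant under $\Gamma$, and it contains the class of a point.
The numbers in Theorem \ref{thm:upper} are
\begin{equation*}
\lambda(\Phi)=\rho([\Phi]|_V),\qquad\mu(\Phi)=\rho(\varphi).
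\end{equation*}
The form $(\alpha^dv,\alpha^dw)\mapsto\chi(v,\alpha^dw)=(-1)^d\chi(\alpha^dv,w)$ on $V$ is well-defined, nondegenerate and invariant.
Hence
\begin{equation}\label{eq:inverse}
\lambda(\Phi^{-1})=\lambda(\Phi)\geq1.
\end{equation}

\section{Entropy and parity of kernels}\label{sec3}

\subsection{Lower bound}

Throughout this subsection $b\geq1$, and $N_k=\binom kb$ for $k\geq b$.
Given divisors $D_1,\dots,D_k$ in the linear system of $L$, each subset $I\subset\{1,\dots,k\}$ with $b$ elements defines a point $\Lambda_I=(D_i)_{i\in I}$ of $\Sigma$.

\begin{lem}\label{lem:expand}
For every rank function $r$, there is a constant $C$ such that
\begin{equation*}
\Bigl|r(L^{-k}E)-\sum_{\#I=b}r(E\otimes\cO_{\Lambda_I})\Bigr|\leq CN_k\frac{|E|}k
\end{equation*}
for all $E$, all $k\geq b$ and all $D_1,\dots,D_k$ no $b+1$ of which meet in a point of $\Supp E$.
\end{lem}

\begin{proof}
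Write $L^{-1}\cong\Cone(\cO_X\to\cO_{D_i})[-1]$ and take the tensor product over $i$.
This gives a filtration of $L^{-k}E$ with graded pieces
\begin{equation*}
\bigoplus_{\#I=p}E\otimes\bigotimes_{i\in I}\cO_{D_i}[-p]\qquad(0\leq p\leq k).
\end{equation*}
The pieces with $p>b$ vanish.
Those with $p<b$ have $O(k^{b-1})$ summands in total.
Each such summand is an iterated extension of at most $2^b$ shifts of objects $L^{-i}E$ with $0\leq i\leq b$.
So the value of $r$ on it is at most $C|E|$ by Lemma \ref{lem:size}.
\end{proof}

The next lemma keeps these errors from accumulating under iteration.

\begin{lem}\label{lem:cone}
Let $r$ be a rank function and $E_0$ be an object with $r(E_0)>0$.
For $k\gg0$, let $\Theta_k$ be an autoequivalence and $M_k$ be a positive number.
Assume that there are $\theta,C>0$ such that
\begin{equation*}
|\Theta_kE|\leq CM_k\Bigl(r(E)+\frac{|E|}k\Bigr),\qquad r(\Theta_kE)\geq M_k\Bigl(\theta r(E)-C\frac{|E|}k\Bigr)
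\end{equation*}
for all $k\gg0$ and all $E=\Theta_k^mE_0$, $m\geq0$.
If $0<\theta'<\theta$, then $h_0(\Theta_k)\geq\log(\theta'M_k)$ for $k\gg0$.
\end{lem}

\begin{proof}
Put $\gamma=\max\{|E_0|/r(E_0),2C/\theta'\}$, and take $k\geq\gamma$ with $C\gamma/k\leq\theta-\theta'$.
If $|E|\leq\gamma r(E)$, then
\begin{equation*}
r(\Theta_kE)\geq\theta'M_kr(E)\quad\text{and}\quad|\Theta_kE|\leq2CM_kr(E)\leq\gamma r(\Theta_kE).
\end{equation*}
By induction $r(\Theta_k^mE_0)\geq(\theta'M_k)^mr(E_0)$, and Lemma \ref{lem:size} applies.
\end{proof}

\begin{prop}\label{prop:exponent}
Let $\Psi$ and $W$ be as in Corollary \ref{cor:square}.
Then $h_0(\Psi L^{-k})\geq b\log k-C$ for $k\gg0$.
\end{prop}

\begin{proof}
Let $\cT$ be the thick subcategory generated by all $\Phi(\cO_x)$ with $\Phi\in\Gamma$ and $x\in X$.
It is stable under $\Gamma$, hence under $-\otimes\cO_\Lambda$, and its objects have support of dimension at most $b$.

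(Step 1)
For $\boldsymbol\Lambda=(\Lambda_1,\dots,\Lambda_j)\in\Sigma^j$, put
\begin{equation*}
Q_{\boldsymbol\Lambda}=\cO_{\Lambda_1}\otimes\Psi^t\bigl(\cO_{\Lambda_2}\otimes\Psi^t(\cdots\otimes\Psi^t(\cO_{\Lambda_j}\otimes\Psi^tG)\cdots)\bigr).
\end{equation*}
These objects are the restrictions of a perfect complex $Q_j$ on $X\times\Sigma^j$, with $Q_0=G$.
Define
\begin{equation*}
r_j(E)=\min_{\boldsymbol\Lambda\in\Sigma^j}\dim H^*(X,Q_{\boldsymbol\Lambda}\otimes E).
\end{equation*}
By semicontinuity, the minimum is attained on a dense open subset.
So $r_j$ is a rank function, and $r_0=|\cdot|$.
By \eqref{eq:transpose}, for each $E$ and general $\Lambda\in\Sigma$,
\begin{equation}\label{eq:recursion}
r_{j+1}(E)=r_j(\Psi(E\otimes\cO_\Lambda)).
\end{equation}

Suppose that $E\in\cT$ and $W\subset\Supp E$.
For general $\Lambda$, the object $E\otimes\cO_\Lambda$ has finite support, and it has a nonzero summand $M$ supported at a point $y\in W$.
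Since $\cO_y$ lies in the thick subcategory generated by $M$, we have $\Supp\Psi(M)\supset Z_\Psi(y)\supset W$.
By \eqref{eq:recursion} and induction, $r_j(E)>0$ for all $j$.
We fix such an object, say $E_0=\Psi(\cO_x)$ with $x\in W$.

(Step 2)
We claim that there are $j\geq1$ and $c>0$ with $r_{j+1}\geq cr_j$ on $\cT$.

Since $\cO_{\Lambda_{j+1}}\otimes\Psi^tG$ lies in the thick subcategory generated by $G$, we have
\begin{equation*}
\Supp Q_{(\Lambda_1,\dots,\Lambda_{j+1})}\subset\Supp Q_{(\Lambda_1,\dots,\Lambda_j)}.
\end{equation*}
The locus in $\Sigma^{j+1}$ where this inclusion is strict is constructible.
Suppose that it is dense for every $j\geq1$.
Choose $\Lambda_1,\Lambda_2,\dots$ with algebraically independent coordinates over a countable field over which all these loci are defined.
This gives an infinite strictly decreasing chain of closed subsets of $X$, which is impossible.

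So for some $j\geq1$ and some dense affine open subset $U\subset\Sigma^{j+1}$, the complex $Q_{j+1}$ and the pullback of $Q_j$ have the same support on $X\times U$.
By Lemma \ref{lem:Tho}, $\delta(Q_{j+1}\otimes G,Q_j)\leq C$ there.
Given $E\in\cT$, restrict to a point $\boldsymbol\Lambda\in U$ which is general with respect to $E$.
Then $Q_{\boldsymbol\Lambda}\otimes E$ is supported on the finite set $\Lambda_1\cap\Supp E$, and so
\begin{equation*}
r_j(E)\leq C\dim H^*(X,Q_{\boldsymbol\Lambda}\otimes G\otimes E)=C(n+1)r_{j+1}(E).
\end{equation*}
This proves the claim.
By \eqref{eq:recursion}, it follows that $r_{i+1}\geq cr_i$ on $\cT$ for all $i\geq j$, and hence $r_{2j}\geq c^jr_j$.

(Step 3)
Put $\Psi_k=\Psi L^{-k}$.
Apply Lemma \ref{lem:expand} to $r_i\circ\Psi$ and general divisors.
Together with \eqref{eq:recursion}, it gives
\begin{equation*}
|r_i(\Psi_kE)-N_kr_{i+1}(E)|\leq CN_k\frac{|E|}k\qquad(E\in\cT,\ 0\leq i<2j).
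\end{equation*}
In particular $|\Psi_kE|\leq CN_k|E|$.
Using these estimates $j$ times, we get
\begin{equation*}
|r_i(\Psi_k^jE)-N_k^jr_{i+j}(E)|\leq CN_k^j\frac{|E|}k\qquad(E\in\cT,\ i=0,j).
\end{equation*}
Thus Lemma \ref{lem:cone} applies with $r=r_j$, $\Theta_k=\Psi_k^j$, $M_k=N_k^j$ and $\theta=c^j$.
It yields $jh_0(\Psi_k)\geq\log(c^jN_k^j/2)$ for $k\gg0$.
\end{proof}

We next estimate the spectral radius.

\begin{lem}\label{lem:radius}
Let $\Psi\in\Gamma$.
\begin{itemize}
\item[(1)] If $\dim Z_\Psi<n+b$, then $\rho([\Psi L^{-k}])=o(k^b)$.
\item[(2)] If $\Gamma$ is equidimensional and $f_\Psi=\id$, then $\rho([\Psi L^{-k}])\leq(|\varepsilon(\Psi)|+o(1))N_k$.
\end{itemize}
\end{lem}

\begin{proof}
By Grothendieck--Riemann--Roch, $[\Psi]$ is given by the correspondence $\mathrm{ch}(K_\Psi)\,p_1^*\mathrm{td}(X)$.
Its components have dimension at most $n+b$, and the one of dimension $n+b$ is the cycle $z=\sum_i(-1)^i[\cH^i(K_\Psi)]_{n+b}$.
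A component of dimension $n+a$ raises the dimension of cycles by $a$.
If $g_k$ denotes the operator which multiplies $i$-dimensional cycles by $k^i$, it follows that
\begin{equation*}
\lim_{k\to\infty}k^{-b}g_k[\Psi L^{-k}]g_k^{-1}=z_*\circ e^{-H}.
\end{equation*}
In case (1) we have $z=0$, and the assertion follows from the continuity of the spectral radius.

In case (2), the general fiber $F$ of $\pi$ is smooth and connected.
So $X\times_BX$ has a unique component $Y$ of maximal dimension $n+b$, and $z=m[Y]$ for an integer $m$.
Then $z_*[\mathrm{pt}]=m[F]$ and $\varepsilon(\Psi)=mH^b\cdot F$.
The correspondence $z\circ H^l\circ z$ is represented by a cycle of dimension $n+2b-l$ on $X\times_BX$.
Hence it vanishes for $l<b$, and for $l=b$ it is a multiple of $[Y]$.
Evaluating on a point shows that $z\circ H^b\circ z=\varepsilon(\Psi)z$.
So on the image of $z_*$, the operator $z_*\circ e^{-H}$ is the sum of the scalar $(-1)^b\varepsilon(\Psi)/b!$ and of terms which lower the dimension.
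Its spectral radius is therefore at most $|\varepsilon(\Psi)|/b!$.
\end{proof}

In the equidimensional case, we must therefore beat the constant $|\varepsilon(\Psi)|$.
This is where parity enters.
For a complex $M$ with cohomology of finite length, let $\ell(M)$ be the length of $\cH(M)$.

\begin{lem}\label{lem:gain}
Let $R=\C[[z_1,\dots,z_n]]$, with maximal ideal $\mathfrak m$, and let $\nu\geq1$.
Let $Q$ be a bounded complex of finite free $R$-modules which is neither even nor odd, and put $\varepsilon=\sum_i(-1)^i\rk Q^i$.
Then there is $c>0$ such that
\begin{equation*}
\ell(Q\otimes_RM)\geq(|\varepsilon|+c)\,\ell(M)
\end{equation*}
for every bounded complex $M$ of finitely generated $R/\mathfrak m^\nu$-modules.
\end{lem}

\begin{proof}
We deform $Q\otimes_RM$ by translating $Q$.
Write $Q=R\otimes_\C Q_0$, with differential given by a matrix $\partial(z)$.
Let $x_i$ denote the action of $z_i$ on $M$, and let $S=\C[[s_1,\dots,s_n]]$.
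Consider the complex of finite free $S$-modules
\begin{equation*}
P=S\otimes_\C Q_0\otimes_\C M,\qquad\text{with differential }\partial(s+x)\pm\partial_M.
\end{equation*}
It makes sense because the $x_i$ are nilpotent, and $P/(s)P=Q\otimes_RM$.
The substitution $z=s+x$ identifies $P$ with $Q\otimes_\C M$, on which $s_i$ acts as $z_i-x_i$.
Hence $\cH(P)=\cH(Q)\otimes_\C\cH(M)$.
A composition series of $\cH(M)$ induces a filtration of this $S$-module with $\ell(M)$ quotients, each a copy of $\cH(Q)$ on which $s_i$ acts as $z_i$.
So $\cH(P)$ has rank $q\ell(M)$, where $q=\rk\cH(Q)\geq|\varepsilon|$.

Let $P'$ be a minimal free complex homotopy equivalent to $P$, and let $p$ be the rank of its total differential over the fraction field of $S$.
Then
\begin{equation}\label{eq:gain}
\ell(Q\otimes_RM)=\rk P'=q\ell(M)+2p.
\end{equation}
If $q>|\varepsilon|$, we may take $c=1$.

Suppose that $q=|\varepsilon|$.
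Then one of $\cH^\pm(Q)$ is a torsion module, and it is nonzero by assumption.
Choose a nonzero class $\tau$ in it.
By Krull's intersection theorem, $\tau$ remains nonzero in $\cH(Q/\mathfrak m^{\nu'}Q)$ for some $\nu'$.
The space $T=\tau\otimes\cH(M)\subset\cH(P)$ has dimension $\ell(M)$.
It consists of $S$-torsion elements, since $R\tau\otimes_\C\cH(M)$ is an iterated extension of copies of $R\tau$.
Moreover, $T$ injects into the cohomology of $(Q/\mathfrak m^{\nu'}Q)\otimes_\C M$.
This quotient of $P$ is annihilated by $(s)^N$, where $N=\nu+\nu'$.
Therefore $T$ injects into $\cH(P/(s)^NP)=\cH(P'/(s)^NP')$.

The cycles of $P'$ whose classes are torsion form a submodule of rank $p$.
Write it as the image of a matrix $\Xi(s)$ of rank $p$.
We have just seen that $\Xi$ modulo $(s)^N$ has rank at least $\ell(M)$ as a $\C$-linear map.
On the other hand, let $D=\dim_\C S/(s)^N$.
By the same substitution as above, the matrix $\Xi(s+y)$ over $S[y_1,\dots,y_n]/(y)^N$ has rank $pD$ as an $S$-linear map.
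Setting $s=0$ does not increase the rank, so $\ell(M)\leq pD$.
By \eqref{eq:gain}, we may take $c=2/D$.
\end{proof}

\begin{prop}\label{prop:constant}
Assume that $\Gamma$ is equidimensional.
Let $\Psi\in\Gamma$ satisfy $f_\Psi=\id$, and assume that $K_\Psi$ is mixed at every point of $F\times F$ for some fiber $F=\pi^{-1}(t)$, $t\in B$.
Then there is $\theta'>|\varepsilon(\Psi)|$ such that $h_0(\Psi L^{-k})\geq\log(\theta'N_k)$ for $k\gg0$.
\end{prop}

\begin{proof}
Fix $x\in F$, and put $\varepsilon=\varepsilon(\Psi)$ and $E_0=\Psi(\cO_x)$.
Note that $\Supp E_0=F$.
Let $\mathbb K_0\subset\C$ be a countable algebraically closed field over which $X$, $L$, $K_\Psi$, $\pi$ and $x$ are defined.
All the objects
\begin{equation*}
E=(\Psi L^{-k})^mE_0\qquad(k\geq b,\ m\geq0)
\end{equation*}
are supported on $F$ and defined over $\mathbb K_0$.

Choose $\Lambda'\in\Sigma$ generic over $\mathbb K_0$, that is, with algebraically independent affine coordinates.
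Let $\mathbb K_1$ be the algebraic closure of $\mathbb K_0(\Lambda')$, and choose divisors $D_1,D_2,\dots$ which are jointly generic over $\mathbb K_1$.
No $b+1$ of them meet in $F$.
The points $\Lambda_I$ are all conjugate under $\Aut(\C/\mathbb K_1)$, and they are conjugate to $\Lambda'$ under $\Aut(\C/\mathbb K_0)$.
Thus the rank function $r=\dim H^*(X,-\otimes\cO_{\Lambda'})$ satisfies $r(E_0)>0$ and
\begin{equation}\label{eq:length}
\ell(E\otimes\cO_{\Lambda_I})=r(E)
\end{equation}
for all $I$ and all $E$ as above.

Put $Q=\Psi^t(\cO_{\Lambda'})=p_{1*}(K_\Psi\otimes p_2^*\cO_{\Lambda'})$.
By \eqref{eq:transpose}, the alternating sum of the ranks of $Q$ is $\varepsilon$, and $r(\Psi M)=\ell(Q\otimes M)$ if $M$ has finite support.
By Lemma \ref{lem:Koszul}, $K_\Psi\otimes p_2^*\cO_{\Lambda'}$ is mixed at all points of $F\times(F\cap\Lambda')$.
As $F\cap\Lambda'$ is finite and nonempty, the support of this complex is finite over a neighborhood of $F$ under $p_1$.
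So $Q$ is mixed at every point of $F$.

Let $y\in F\cap\Lambda_I$.
The stalk of $\kappa_t\otimes\cO_{\Lambda_I}$ at $y$ has cohomology of finite length, so it is quasi-isomorphic to a bounded complex of modules of finite length.
These modules are annihilated by some $\mathfrak m_y^\nu$.
By Lemma \ref{lem:gain}, there is $c>0$ such that
\begin{equation*}
\ell\bigl((Q\otimes E'\otimes\kappa_t\otimes\cO_{\Lambda_I})_y\bigr)\geq(|\varepsilon|+c)\,\ell\bigl((E'\otimes\kappa_t\otimes\cO_{\Lambda_I})_y\bigr)
\end{equation*}
for all $E'\in D^b(X)$.
This property of the pair $(\Lambda_I,y)$ is invariant under $\Aut(\C/\mathbb K_1)$, and the pairs lie in finitely many orbits.
So one constant $c$ works for all of them.
For $E'=E$ as above, Lemma \ref{lem:thin} allows us to remove $\kappa_t$ from both sides.
Summing over $y$ and using \eqref{eq:length}, we obtain
\begin{equation*}
r(\Psi(E\otimes\cO_{\Lambda_I}))\geq(|\varepsilon|+c)\,r(E).
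\end{equation*}
By Lemma \ref{lem:size} and \eqref{eq:length}, we also have $|\Psi(E\otimes\cO_{\Lambda_I})|\leq Cr(E)$.
Now Lemma \ref{lem:expand}, applied to $|\Psi(-)|$ and to $r\circ\Psi$, gives the hypotheses of Lemma \ref{lem:cone} with $\Theta_k=\Psi L^{-k}$, $M_k=N_k$ and $\theta=|\varepsilon|+c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
(1)
Combine Corollary \ref{cor:square}, Proposition \ref{prop:exponent} and Lemma \ref{lem:radius} (1).

(2)
Take $\Phi\in\Gamma$ such that $K_\Phi$ is mixed at a point $(x,y)$.
Then $\Phi$ is not standard, so $b\geq1$.
Let $F$ be the fiber through $x$, and put
\begin{equation*}
\Psi=\Omega L^a\Phi^{-1}L^a\Phi L^a\Omega\qquad(a\gg0).
\end{equation*}
Then $f_\Psi=\id$.
By Lemma \ref{lem:chain} (1), the complex $\bK$ attached to $\Omega,\Phi,\Phi^{-1},\Omega$ is mixed at $(x',x,y,x,x'')$ for all $x',x''\in F$.
By Lemma \ref{lem:chain} (3), $K_\Psi$ is mixed at every point of $F\times F$.
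The assertion follows from Proposition \ref{prop:constant} and Lemma \ref{lem:radius} (2).
\end{proof}

\subsection{Upper bound}

Throughout this subsection, $\Gamma$ has pure parity.
We allow $b=0$.

\begin{lem}\label{lem:CM}
Let $\Phi\in\Gamma$, and let $W,W'\subset X$ be irreducible closed subsets of dimension $b$ with $W\times W'\subset Z_\Phi$.
Then the stalk of $\cH(K_\Phi)$ at the generic point $\xi$ of $W\times W'$ is a Cohen--Macaulay module of dimension $n-b$.
In particular, $\Gamma$ is equidimensional.
\end{lem}

\begin{proof}
Let $p$ be the projective dimension of this stalk, and let $p'$ be that of $\cH(K_{\Phi^{-1}})$ at the generic point of $W'\times W$.
Since $Z_\Phi$ has codimension at least $n-b$, we have $p,p'\geq n-b$.

Consider the complex $\bK$ attached to the sequence $\Phi,\Phi^{-1},\dots,\Phi,\Phi^{-1}$ of length $2j$.
It is nowhere mixed by Lemma \ref{lem:chain} (3) and pure parity.
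The local ring of $X^{2j+1}$ at the generic point of $W\times W'\times W\times\dots\times W$ is regular of dimension $(2j+1)(n-b)$.
So Lemma \ref{lem:chain} (2) gives
\begin{equation*}
j(p+p')\leq(2j+1)(n-b).
\end{equation*}
Letting $j\to\infty$, we find $p=p'=n-b$.

The local ring at $\xi$ has dimension $2(n-b)$.
Hence the stalk has depth $n-b$, while its dimension is at most $n-b$.
This proves the first assertion and shows that $\dim Z_\Phi=n+b$.
By Corollary \ref{cor:square}, the hypothesis holds for some $\Phi$.
\end{proof}

We may now use the notation of Section \ref{sec:fib}.

\begin{lem}\label{lem:fiber}
Let $\Phi\in\Gamma$ and $t\in B$.
Let $W$ and $W'$ be irreducible components of $\pi^{-1}(t)$ and of $F'=\pi^{-1}(f_\Phi(t))$.
Then, for general $(y,y')\in W\times W'$,
\begin{equation*}
\hom(\cO_{y'},\Phi(\cO_y))\leq2^n|\varepsilon(\Phi)|.
\end{equation*}
\end{lem}

\begin{proof}
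Let $\eta$ be the generic point of $W$, and let $K_\eta$ be the restriction of $K_\Phi$ to $X_\eta=\eta\times X$.
It is supported on $\eta\times F'$.
Let $W''$ be a component of $F'$ with $W\times W''\subset Z_\Phi$, and let $\xi$ be the generic point of $W\times W''$.
A regular system of parameters of $\cO_{X,\eta}$ has $n-b$ elements, and it is a system of parameters for $\cH(K_\Phi)_\xi$.
By Lemma \ref{lem:CM}, it is a regular sequence on this module.
So the cohomology of $K_\eta$ at $\xi$ occurs only in degrees of the same parity as that of $K_\Phi$.
Let $m(W'')$ be its length, and put $m(W'')=0$ for the other components of $F'$.
Since the Euler characteristic is constant in families and all the signs agree,
\begin{equation*}
|\varepsilon(\Phi)|=|\chi(X_\eta,K_\eta\otimes\cO_\Lambda)|=\sum_{W''}m(W'')\,H^b\cdot W''\geq m(W').
\end{equation*}

The local ring of $X_\eta$ at the generic point of $W\times W'$ is regular of dimension $n-b$, so the Betti numbers of its residue field add up to $2^{n-b}$.
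Hence the derived fiber of $K_\Phi$ at this point has total dimension at most $2^{n-b}m(W')$.
The same then holds at a general point $(y,y')$, where this dimension is $\hom(\cO_{y'},\Phi(\cO_y))$.
\end{proof}

We measure the size of an object along the fibers by
\begin{equation*}
\sigma(E)=\max_{t\in B}|E\otimes\kappa_t|.
\end{equation*}

\begin{prop}\label{prop:fiber}
There is a constant $C$ such that $\sigma(\Phi G)\leq C\,\|[\Phi]^{-1}|_V\|$ for all $\Phi\in\Gamma$.
\end{prop}

\begin{proof}
The kernels $\kappa\otimes p_2^*G^\vee$ and $K_\Omega$ have the same support.
Apply Lemma \ref{lem:Tho} on $X\times X$ and evaluate the functors on $\cO_y$.
This shows that
\begin{equation*}
\delta\bigl(\{L^i\Omega(\cO_y)\}_{1\leq i\leq n+1},\,G^\vee\otimes\kappa_{\pi(y)}\bigr)\leq C
\end{equation*}
with $C$ independent of $y$.
Therefore, for all $E$, all $t\in B$ and all $y\in\pi^{-1}(t)$,
\begin{equation}\label{eq:test}
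|E\otimes\kappa_t|=\hom(G^\vee\otimes\kappa_t,E)\leq C\sum_{i=1}^{n+1}\hom(L^i\Omega(\cO_y),E).
\end{equation}

Fix $t$, and put $t'=f_\Phi^{-1}(t)$.
For $y\in\pi^{-1}(t)$, put $P_i=\Phi^{-1}L^i\Omega(\cO_y)$.
By \eqref{eq:test}, Lemma \ref{lem:size} and Lemma \ref{lem:thin},
\begin{equation*}
|\Phi G\otimes\kappa_t|\leq C\sum_i\hom(P_i,G)\leq C\sum_i|P_i|\leq C\sum_i|P_i\otimes\kappa_{t'}|.
\end{equation*}
Applying \eqref{eq:test} once more, we get for any $y'\in\pi^{-1}(t')$
\begin{equation*}
|\Phi G\otimes\kappa_t|\leq C\sum_{i,j}\hom(\cO_{y'},\Phi_{ij}(\cO_y)),\qquad\Phi_{ij}=\Omega^{-1}L^{-j}\Phi^{-1}L^i\Omega\in\Gamma.
\end{equation*}
Choose $(y,y')$ general in a product of components of the two fibers.
By Lemma \ref{lem:fiber}, the right side is at most $C\sum_{i,j}|\varepsilon(\Phi_{ij})|$.
Finally, $\varepsilon(\Phi_{ij})$ is the value of a fixed linear form on the image of the fixed vector $[L^i\Omega(\cO_y)]\in V$ under $[\Phi]^{-1}$.
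\end{proof}

The next lemma turns a bound along the fibers into a global one, at the price of twists by line bundles from the base.

\begin{lem}\label{lem:global}
There is a constant $C$ with the following property.
If the cohomology sheaves of $E\in D^b(X)$ lie in an interval of length $w\geq1$, then
\begin{equation*}
\delta(\{G\otimes A^a\}_{a\geq0},E)\leq Cw^2(\sigma(E)+1).
\end{equation*}
\end{lem}

\begin{proof}
First let $Q\in D^b(\PP^e)$ be an object whose derived fibers $Q|_t$ all have total dimension at most $s$ and lie in degrees $[-w',0]$.
We construct objects $Q_i$ with cohomology in degrees at most $-i$, starting from $Q_0=Q$.
The fiber of the sheaf $\cH^{-i}(Q_i)$ at $t$ is $H^{-i}(Q_i|_t)$; let $s_i$ be the maximum of its dimension.
For $a\gg0$, the sheaf $\cH^{-i}(Q_i)(a)$ is globally generated.
Then it is generated by $s_i+e$ general sections, because failing to generate at a given point is a condition of codimension at least $e+1$.
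By Serre vanishing, these sections lift to a morphism
\begin{equation*}
\cO(-a)^{\oplus(s_i+e)}[i]\to Q_i,
\end{equation*}
and we let $Q_{i+1}$ be its cone.
The fibers of $Q_i$ and $Q$ agree in degrees below $-i$.
Hence $s_{i+1}\leq(s_i+e)+s$, and so $s_i+e\leq(i+1)(s+e)$.

For $i=w'+e+1$, we have $\Hom(Q,Q_i)=0$, since $\mathrm{Coh}(\PP^e)$ has homological dimension $e$.
So $Q$ is a direct summand of $\Cone(Q\to Q_i)[-1]$, and
\begin{equation*}
\delta(\{\cO(-a)\}_{a\geq0},Q)\leq(w'+e+1)^2(s+e).
\end{equation*}
Applying this to a shift of $Q^\vee$ and dualizing gives the same bound for $\{\cO(a)\}_{a\geq0}$.

Now take $Q=\pi_*(G\otimes E)$.
By the projection formula, $Q|_t$ has total dimension $|E\otimes\kappa_t|\leq\sigma(E)$.
These fibers lie in a common interval of length $w+n+e$.
The functor with kernel $\kappa\otimes(G\boxtimes G)$ sends $E$ to $G\otimes\pi^*Q$.
Since $\Supp\kappa$ contains the diagonal, Lemma \ref{lem:Tho} gives $\delta(G\otimes\pi^*Q,E)\leq C$, with $C$ independent of $E$.
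Combining the two bounds proves the lemma.
\end{proof}

\begin{lem}\label{lem:product}
Every $\Phi\in\Gamma$ satisfies $\lambda(\Phi)\mu(\Phi)\leq\rho([\Phi])$.
\end{lem}

\begin{proof}
Call $\beta\in\cA$ positive if it is a product of $j\leq d$ pullbacks of ample classes on $B$.
Positive classes span $\cA$ and are preserved by $\varphi$.
For such a class, write $\alpha^{d-j}\beta=c(\beta)\alpha^d$.
Every $j$-dimensional subvariety of $B$ is a component of a proper intersection of $d-j$ hypersurface sections.
So by the projection formula, the degree of $\beta$ on a fixed $j$-dimensional subvariety of $X$ lies between $0$ and $Cc(\beta)$, with $C$ independent of $\beta$.
It follows that $\|\beta\|\leq Cc(\beta)$ for all positive $\beta$.

Choose a positive $\beta$ of degree $j$ with $\limsup_m\|\varphi^m\beta\|^{1/m}=\mu(\Phi)$.
By \eqref{eq:semilinear},
\begin{equation*}
\alpha^{d-j}\,[\Phi]^m(\beta v)=c(\varphi^m\beta)\,[\Phi]^m(\alpha^dv)\qquad(v\in\cN(X)).
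\end{equation*}
Hence $\|\varphi^m\beta\|\cdot\|[\Phi]^m|_V\|\leq C\|[\Phi]^m\|$, and we take $m$-th roots.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By Lemmas \ref{lem:CM} and \ref{lem:product}, it remains to prove the first inequality.
The cohomology sheaves of $\Phi^mG$ lie in an interval of length $O(m)$.
By Proposition \ref{prop:fiber} and Lemma \ref{lem:global}, for each $m\geq1$ there is an integer $c_m\geq1$ such that
\begin{equation}\label{eq:step}
\delta(\{G\otimes A^a\}_{0\leq a\leq c_m},\Phi^mG)\leq R_m,\qquad R_m=Cm^2\|[\Phi]^{-m}|_V\|,
\end{equation}
where $C$ does not depend on $m$.

Fix $m$.
By Proposition \ref{prop:fib} (3), the conjugate of $-\otimes A$ by $\Phi^i$ is the tensor product with a nef line bundle $A_i$, and $c_1(A_i)=\varphi^i\alpha$.
Applying $\Phi^m$ and \eqref{eq:step} repeatedly, we get for every $N\geq1$
\begin{equation*}
\delta(\{G\otimes M\}_M,\Phi^{mN}G)\leq R_m^N,
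\end{equation*}
where $M$ runs over the line bundles $\bigotimes_{i=0}^{N-1}A_{mi}^{a_i}$ with $0\leq a_i\leq c_m$.
These are nef, so the Kodaira vanishing theorem gives
\begin{equation*}
|G\otimes M|=\chi(X,G\otimes G\otimes M)\leq C(c_mN)^n\max\|\varphi^{i_1}(\alpha)\cdots\varphi^{i_j}(\alpha)\|.
\end{equation*}
Here the maximum is over $0\leq j\leq n$ and $0\leq i_1\leq\dots\leq i_j\leq mN$.

Let $\mu'>\mu(\Phi)\geq1$, so that $\|\varphi^i\|\leq C\mu'^i$ for all $i\geq0$.
Since
\begin{equation*}
\varphi^{i_1}(\alpha)\cdots\varphi^{i_j}(\alpha)=\varphi^{i_1}\bigl(\alpha\,\varphi^{i_2-i_1}(\alpha\cdots\varphi^{i_j-i_{j-1}}(\alpha)\cdots)\bigr),
\end{equation*}
the maximum is at most $C\mu'^{mN}$.
Thus $|\Phi^{mN}G|\leq CR_m^N(c_mN)^n\mu'^{mN}$, and letting $N\to\infty$ gives
\begin{equation*}
h_0(\Phi)\leq\frac1m\log R_m+\log\mu'.
\end{equation*}
As $m\to\infty$, the first term tends to $\log\lambda(\Phi)$ by \eqref{eq:inverse}.
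Since $\mu'>\mu(\Phi)$ was arbitrary, the theorem follows.
\end{proof}

\section{Application to the Gromov--Yomdin property}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Gamma$ has pure parity, then \eqref{eq:GY} follows from Theorems \ref{thm:upper} and \ref{thm:KST}.
Conversely, assume that $\Gamma$ has the Gromov--Yomdin property.
Then it is equidimensional: this is clear if $b=0$, and follows from Theorem \ref{thm:lower} (1) if $b\geq1$.
So it has pure parity by Theorem \ref{thm:lower} (2).
\end{proof}

In particular, both inequalities in Theorem \ref{thm:upper} are equalities.
Whenever Conjecture \ref{conj} holds for $X$, the entropy of each autoequivalence is the sum of a contribution from the fibers of $\pi$ and one from its base.

Following Uehara, an autoequivalence $\Phi$ is of {\em $K$-equivalent type} if $\Phi(\cO_x)$ has finite support for general $x$.
These autoequivalences form a subgroup, which is all of $\Aut D^b(X)$ if $\omega_X$ or $\omega_X^{-1}$ is big \cite{Kaw},\cite[Section 4]{Ueh}.

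\begin{prop}\label{prop:Ktype}
If $D^b(X)$ has a non-standard autoequivalence which is of $K$-equivalent type, or which acts trivially on $\cN(X)$, then Conjecture \ref{conj} fails for $X$.
\end{prop}

\begin{proof}
Let $\Gamma$ be generated by this autoequivalence and $L$, so that $b\geq1$.
Suppose that $\Gamma$ has the Gromov--Yomdin property.
Then it has pure parity and is equidimensional, so it contains $\Omega$ as in Proposition \ref{prop:fib} (2).
Every $\Omega(\cO_x)$ has support of dimension $b$, which is impossible in the first case.
Moreover, $\varepsilon(\Omega)\neq0$ by Lemma \ref{lem:fiber}.
In the second case, $\Gamma$ fixes the class of a point, and so $\varepsilon(\Omega)=\chi(X,\cO_x\otimes\cO_\Lambda)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:big}]
The kernel of a standard autoequivalence is a shifted sheaf, so one implication follows from Theorem \ref{thm:main}.
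The other follows from Proposition \ref{prop:Ktype}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pos}]
If there is a non-standard autoequivalence, apply Theorem \ref{thm:lower} (1).
Otherwise every autoequivalence has the form $\Phi=f^*(-\otimes M)[i]$ and satisfies \eqref{eq:GY}.
The operator $[\Phi]$ preserves the filtration by dimension and acts as $\pm f^*$ on the graded pieces.
Hence $h_0(\Phi)=h_0(f^*)$, and this equals $h_\mathrm{top}(f)$ by \cite{KT}.
\end{proof}

\section{Examples}\label{sec5}

We will use the following observation several times.
If $\Phi$ fixes $\cO_x$ for general $x$, and $\Phi E\cong E[i]$ for some $E\neq0$ and $i\neq0$, then $\Phi$ is non-standard and of $K$-equivalent type.
So Conjecture \ref{conj} fails for $X$ by Proposition \ref{prop:Ktype}.

\subsection{Spherical objects}\label{sec:sph}

An object $E$ is {\em spherical} if $E\otimes\omega_X\cong E$ and $\Hom^*(E,E)\cong\C\oplus\C[-n]$.
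It defines an autoequivalence $T_E$ with kernel $\Cone(E^\vee\boxtimes E\to\cO_\Delta)$, and $T_EE\cong E[1-n]$ \cite{ST}.

\begin{lem}\label{lem:twist}
Let $n\geq2$, and let $E$ be a spherical object which is locally a direct sum of even shifts of $\cO_X$.
If $n$ is even, then the kernel of $T_E^{-1}$ is neither even nor odd.
If $n$ is odd, then the same holds for $(T_ET_{E\otimes L^a})^{-1}$ with $a\gg0$.
\end{lem}

\begin{proof}
Suppose that a kernel $K$ fits into a triangle $P\to\cO_\Delta\to K$, where $\cH(P^\vee)$ is nonzero and torsion-free and occurs only in degrees congruent to $n$ modulo $2$.
The complex $\cO_\Delta^\vee$ is a torsion sheaf placed in degree $n$, so $\cO_\Delta^\vee\to P^\vee$ vanishes on cohomology sheaves.
Hence $K^\vee$ has cohomology of both parities, and so does the kernel of the inverse functor.
For even $n$, this applies to $T_E$ with $P=E^\vee\boxtimes E$.

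For odd $n$, put $E'=E\otimes L^a$.
The kernel of $T_ET_{E'}$ fits into such a triangle with
\begin{equation*}
P=\Cone\bigl(\Hom^*(E,E')\otimes E'^\vee\boxtimes E\xrightarrow{\ g\ }(E^\vee\boxtimes E)\oplus(E'^\vee\boxtimes E')\bigr),
\end{equation*}
where the two components of $g$ evaluate a morphism on the first and on the second factor.
For $a\gg0$, the space $\Hom^*(E,E')=H^0(X,\cH(E^\vee\otimes E)\otimes L^a)$ is even, and it surjects onto the sum of the fibers at any two distinct points.
So $\cH(g)$ is a map of vector bundles in even degrees which is surjective off the diagonal, and it has nonzero kernel for $a\gg0$.
Its dual is injective with nonzero cokernel.
This cokernel has projective dimension at most one and is locally free outside a set of codimension $n\geq2$, so it is torsion-free.
It equals $\cH(P^\vee)$ and occurs in odd degrees, as required.
\end{proof}

\begin{prop}\label{prop:sph}
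If $n\geq2$ and $D^b(X)$ contains a spherical object $E$, then Conjecture \ref{conj} fails for $X$.
\end{prop}

\begin{proof}
If $\Supp E\neq X$, the observation above applies to $T_E$.
So assume that $\Supp E=X$, and suppose that $\Aut D^b(X)$ has pure parity.
By Lemma \ref{lem:chain} (3), the complex $\bK$ attached to $T_E,T_E$ is nowhere mixed.
Off the diagonals it is $E^\vee\boxtimes(E\otimes E^\vee)\boxtimes E[2]$.
So $E\otimes E^\vee$ is nowhere mixed.
It is even, because the identity of $E$ is nonzero at every point.

Let $\partial$ be the differential of a minimal free model of $E$ over a completed local ring $\C[[z_1,\dots,z_n]]$.
The derivative of the matrix $\partial$ with respect to $z_i$ is a cocycle of degree one in the endomorphism complex, so it is a coboundary.
Hence the proper ideal generated by the entries of $\partial$ is stable under all partial derivatives, and therefore it is zero.
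Thus $E$ is locally a direct sum of shifts of $\cO_X$.
These shifts have the same parity since $E\otimes E^\vee$ is even.
After shifting $E$, Lemma \ref{lem:twist} gives a contradiction.
We conclude by Theorem \ref{thm:main}.
\end{proof}

\subsection{$\PP$-objects}

An object $E$ is a {\em $\PP$-object} if $n>0$ is even, $E\otimes\omega_X\cong E$, and $\Hom^*(E,E)\cong\C[h]/(h^{n/2+1})$ with $\deg h=2$.
It defines an autoequivalence $P_E$ with kernel
\begin{equation}\label{eq:Ptwist}
\Cone\bigl(\Cone(E^\vee\boxtimes E[-2]\xrightarrow{h^\vee\boxtimes\id-\id\boxtimes h}E^\vee\boxtimes E)\to\cO_\Delta\bigr),
\end{equation}
and $P_EE\cong E[-n]$ \cite{HT}.
The case of $\cO_X$ on a hyperk\"ahler manifold in the next proposition is due to Yoshida \cite{Yo2}.

\begin{prop}\label{prop:P}
If $D^b(X)$ contains a $\PP$-object $E$, then Conjecture \ref{conj} fails for $X$.
\end{prop}

\begin{proof}
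If $\Supp E\neq X$, the observation above applies to $P_E$.
Otherwise the inner cone in \eqref{eq:Ptwist} has full support, because it is the cone of a nilpotent graded endomorphism.
Then $P_E$ is not standard.
It acts trivially on $\cN(X)$, so Proposition \ref{prop:Ktype} applies.
\end{proof}

Propositions \ref{prop:sph} and \ref{prop:P} prove Corollary \ref{cor:sph}, since the structure sheaf of a strict Calabi--Yau manifold is spherical.

\subsection{Orthogonally spherical objects}

Let $Y$ be a smooth projective variety, and let $\mathcal E\in D^b(Y\times X)$ be an orthogonally spherical object of Anno--Logvinenko \cite{AL}, in the form given in \cite[Definition 5.8]{Kim}.
Its twist fixes $\cO_x$ whenever $x$ lies outside the supports of all the fibers $\mathcal E_p$, $p\in Y$.
It sends $\mathcal E_p$ to $\mathcal E_p[1-n+\dim Y]$ by \cite[Lemma 2.9 and Theorem 5.10]{Kim}.
Kim showed that this twist satisfies \eqref{eq:GY} if $[\mathcal E_p]\neq0$.
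In contrast, the observation above gives the following.

\begin{prop}
If $n-\dim Y\geq2$ and the supports of the $\mathcal E_p$ do not cover $X$, then Conjecture \ref{conj} fails for $X$.
\end{prop}

\subsection{Varieties with numerically trivial canonical bundle}

\begin{proof}[Proof of Corollary \ref{cor:CY}]
By the Beauville--Bogomolov theorem \cite{Bea1}, $X$ has a finite \'etale Galois cover
\begin{equation*}
X'=T\times Y_1\times\dots\times Y_r,
\end{equation*}
where $T$ is an abelian variety and each $Y_i$ is a hyperk\"ahler manifold or a simply connected strict Calabi--Yau manifold of dimension at least three.
The Galois group $\Pi$ preserves this decomposition up to a permutation of the $Y_i$ \cite[Section 3]{Bea2}.
Assume that $r\geq1$.
By Theorem \ref{thm:main}, it is enough to find an autoequivalence of $D^b(X)$ whose kernel is neither even nor odd.

Since $H^1(Y_i,\cO_{Y_i})=0$, the pullback $L'$ of $L$ is an external product of ample line bundles on the factors.
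Let $L_i$ be its factor on $Y_i$; these are permuted by $\Pi$.
Define an autoequivalence $\Phi_i$ of $D^b(Y_i)$ by
\begin{equation*}
\Phi_i=
\begin{cases}
P_{\cO} & (\text{if } Y_i \text{ is hyperk\"ahler}),\\
T_{\cO}^{-1} & (\text{if } Y_i \text{ is Calabi--Yau of even dimension}),\\
(T_{\cO}T_{L_i^a})^{-1} & (\text{if } Y_i \text{ is Calabi--Yau of odd dimension}),
\end{cases}
\end{equation*}
with the same $a\gg0$ for all $i$.
Each kernel $K_{\Phi_i}$ is somewhere mixed, by Lemma \ref{lem:twist} and by restricting \eqref{eq:Ptwist} to the complement of the diagonal.
So the kernel of $\Phi=\id_T\boxtimes\Phi_1\boxtimes\dots\boxtimes\Phi_r$ is somewhere mixed, and its isomorphism class is invariant under the diagonal action of $\Pi$.
By Lemma \ref{lem:chain}, the same is true for $\Psi=(\Phi L'^c)^{\#\Pi}$ with $c\gg0$.

By \cite[Theorem 6]{Plo}, the obstruction to linearizing the kernel of a $\Pi$-invariant autoequivalence is given by a group homomorphism to $H^2(\Pi,\C^*)$.
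This group is annihilated by $\#\Pi$, so $K_\Psi$ can be linearized.
By the same theorem, $\Psi$ descends to an autoequivalence of $D^b(X)$, whose kernel pulls back to $\bigoplus_{g\in\Pi}(g\times\id)^*K_\Psi$.
This kernel is neither even nor odd.
\end{proof}

\end{document}
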